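\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Gonality of modular curves, uniformly in the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a modular curve of index $\mu$ over an algebraically closed field has gonality at least $c\mu/(\log 2\mu)^{17}$, where $c>0$ is an absolute constant. Thus the linear bound of Zograf and Abramovich holds in all characteristics at once, up to a power of the logarithm. The proof is algebraic, and uses Hecke correspondences and vector bundles on the $j$-line in place of the Li--Yau inequality. As an application, we bound the index of the Galois image of a non-isotrivial elliptic curve over a function field by a nearly linear function of the gonality, independently of the characteristic.
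\end{abstract}
\maketitle

\section{Introduction}

How small can the degree of a nonconstant function on a modular curve be? Let $k$ be an algebraically closed field of characteristic $p\geq 0$, and let $X$ be a modular curve over $k$. We write $\gon(X)$ for the least degree of a nonconstant map $X\to\PP^1_k$. The degree $\mu$ of the $j$-invariant on $X$ is called the \emph{index} of $X$, so $\gon(X)\leq\mu$.

Over $\C$ no function does much better than $j$. Zograf \cite{Zog} and Abramovich \cite{Abr} proved a linear lower bound, which in Abramovich's form reads
\begin{equation}\label{E:abr}
\gon(X)\geq \tfrac{7}{800}\,\mu .
\end{equation}
The reason is that a function of small degree produces a small eigenvalue of the Laplacian \cite{LY}, and congruence subgroups have a spectral gap.

Now reduce $X$ modulo a prime $p$. The gonality can drop, and there is no Laplacian to control the drop. For a given curve it drops at only finitely many primes, but these primes depend on the curve. When $p$ is small, the supersingular points supply many points over $\F_{p^2}$, and these obstruct functions of small degree. This obstruction weakens as $p$ grows: about $p\mu/12$ supersingular points are being compared with the $p^2+1$ points of a line. For $X_0(N)$ in a characteristic $p$ near $N^2$, for example, the comparison gives nothing.

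Our main result, proved in \S\ref{S:main}, is a nearly linear bound in which $p$ does not appear.

\begin{theorem}[Uniform gonality bound]\label{T:main}
Let $X$ be a modular curve of index $\mu$ over an algebraically closed field of any characteristic. Then
\[
\gon(X)\ \geq\ \frac{\mu}{10^{6}\,(3\log_2 2\mu)^{17}}.
\]
\end{theorem}

\noindent{\bf 1.} We use the term \emph{modular curve} in the sense of Poonen \cite{Poo}; see \S\ref{S:notation}. It covers every congruence subgroup of level prime to $p$, and also the Igusa curves and curves of mixed level.

\smallskip
\noindent{\bf 2.} The exponent of $\mu$ is optimal. We have not been able to remove the logarithm, so we do not settle whether \eqref{E:abr} holds in all characteristics with some absolute constant. We have not tried to optimize the numbers $17$ and $10^6$.

\smallskip
\noindent{\bf 3.} A linear bound whose constant depends on $p$ is much easier. The short Lemmas~\ref{L:smallp} and~\ref{L:igusa} give $\gon(X)\geq \mu/(30p)$. We use this only for $p=O(\log\mu)$.

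\smallskip
\noindent{\bf 4.} Poonen \cite{Poo} proved that, for fixed $k$, the gonality tends to infinity in every sequence of distinct modular curves. Nguyen and Saito \cite{NS} had earlier treated $X_0(N)$. The published bounds over $\overline{\F}_p$ that we know of rely on the Castelnuovo--Severi inequality, and grow at most like $\sqrt{\mu}$.

\smallskip
\noindent{\bf 5.} Over $\C$, Ellenberg, Hall and Kowalski \cite{EHK} obtained bounds of the shape $\mu/(\log 2\mu)^A$ for covers of degree $\mu$ with suitable expansion properties. They pointed out that neither the Li--Yau inequality nor lifting applies in characteristic $p$, and asked what remains true there. Theorem~\ref{T:main} recovers a bound of their shape for modular curves. For other covers in characteristic $p$, see \cite{CT}. The combinatorial Li--Yau inequality of \cite{CKK} gives linear bounds for Drinfeld modular curves, but it uses degeneration over a valued field, and our curves are defined over $\overline{\F}_p$.

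\medskip

We deduce Theorem~\ref{T:main} from a lower bound for heights in the field of all modular functions, Theorem~\ref{T:height}. The proof starts from the fact that a function of small height has many Galois conjugates of the same height. This is also the starting point of the work of Amoroso and Masser \cite{AM} on number fields.

By counting monomials, we find that about $\log\mu$ functions of small height always satisfy a polynomial relation of low degree. (Couveignes \cite{Cou} uses relations of this kind to count number fields.) Differentiating the relations, we obtain a vector space $V$ of dimension $O(\log\mu)$, spanned by formal differentials of functions of small height. The Galois group acts on $V$ by matrices of small height, and we convert this action into an equivariant vector bundle that is close to the trivial bundle.

The bundle has a finite set $W\subset\R/\Z$ of weights at the cusp. Some weight is far from zero, because the $j$-line has no nonzero differential whose only pole is simple. On the other hand, if $V$ is stable under the substitution $q\mapsto q^m$, then $W$ is nearly stable under multiplication by $m$. This cannot happen for all small $m$. Hence a small increase in the level enlarges $V$, and repeating the step violates the bound on its dimension.

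\subsection{Outline of paper}
In \S\ref{S:notation} we fix notation and list the standard facts that we use. In \S\ref{S:main} we state the height bound and four lemmas, and we derive both theorems from the lemmas. Applications are in \S\ref{S:applications}. In \S\ref{S:lemmas} we construct invariant bundles and define their weights. The two main lemmas are proved in \S\ref{S:weights} and \S\ref{S:spaces}. Small characteristics and Igusa curves are treated in \S\ref{S:smallp}.

\section{Notation}\label{S:notation}

The letters $m,M,N$ denote positive integers that are invertible in $k$. Fix a compatible system of primitive roots of unity in $k$. Let $X(M)$ be the corresponding smooth, projective, connected modular curve of full level $M$, with function field $K_M$. Put
\[
K_1=k(j),\qquad K=\bigcup_M K_M,\qquad \mu_M=[K_M:K_1].
\]
We use the following classical facts \cite{Ig59,KM}.
\begin{enumerate}
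\item[(F1)] The extension $K_M/K_1$ is Galois with group $\SL_2(\Z/M)/\{\pm1\}$, so $\mu_M\leq M^3$. If $p\neq 2,3$ and $M\geq3$, it is ramified exactly over $j=0,1728,\infty$, with indices $3,2,M$.
\item[(F2)] The $q$-expansion defines a valuation $v$ on $K$ with $v(q)=1$. The completion of $K_M$ at $v$ is $k((q^{1/M}))$. We write $\infty$ for the corresponding point of $X(M)$.
\item[(F3)] There is a $k$-automorphism $t_m$ of $K$ with $(t_mf)(q)=f(q^m)$, and $t_m^{\pm1}K_M\subseteq K_{mM}$. The field $k(j,t_mj)$ is the function field of $X_0(m)$. Its degree over each of $k(j)$ and $k(t_mj)$ is $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)\leq m^2$.
\end{enumerate}
We set $G=\Gal(K/K_1)$.

For $p>0$ and $N\geq3$, let $X(p^e;N)\to X(N)$ be the Igusa cover of level $p^e$, which is Galois with group $(\Z/p^e)^\times$. When $p=0$ we read $X(p^e;N)$ as $X(N)$. A \emph{modular curve} is a smooth projective curve whose function field lies between $k(j)$ and the function field of some $X(p^e;N)$.

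Let $a$ be a finite tuple or a matrix with entries in $K_M$. Let $D$ be the least effective divisor on $X(M)$ that bounds the poles of all its entries. The \emph{height} of $a$ is
\[
h(a)=\deg(D)/\mu_M .
\]
This does not depend on $M$, and it is invariant under $G$. By (F3), the functions $j$ and $t_mj$ have the same degree on $X(mM)$, and therefore
\begin{equation}\label{E:degree}
[K_{mM}:t_mK_M]=\mu_{mM}/\mu_M .
\end{equation}
So $h$ is also invariant under $t_m$. We need two further properties.
\begin{enumerate}
\item[(H1)] Suppose each entry of $b$ is a polynomial over $k$ in the entries of tuples $a^{(1)},\dots,a^{(s)}$, of degree at most $T_i$ in the entries of $a^{(i)}$. Then $h(b)\leq\sum T_i\,h(a^{(i)})$.
\item[(H2)] If $a_0$ is a nonzero entry of $a$, then $h(a/a_0)\leq h(a)$.
\end{enumerate}
The first is clear. For the second, the poles of $a/a_0$ are bounded by the effective divisor $D+\operatorname{div}(a_0)$.

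A \emph{$G$-space} is a finite-dimensional $K$-vector space $V$ with a semilinear action of $G$ in which every vector has open stabilizer. A basis $\be=(e_1,\dots,e_\rho)$ is \emph{$\eta$-stable} if, for every $\sigma\in G$, the matrix expressing $\sigma\be$ in terms of $\be$ has height at most $\eta$. An \emph{$\eta$-bounded lift of $t_m$} to $(V,\be)$ is a $t_m$-semilinear bijection $t\colon V\to V$ such that
\begin{itemize}
\item $\sigma t=t\sigma'$ on $V$ whenever $\sigma,\sigma'\in G$ satisfy $\sigma t_m=t_m\sigma'$ on $K$, and
\item both transition matrices between $\be$ and $t\be$ have height at most $\eta$.
\end{itemize}
Finally, $\Omega=K\,dj$ is the space of differentials of $K$ over $k$, and $\|w\|$ is the distance from $w\in\R/\Z$ to $0$.

\section{Main theorem}\label{S:main}

\begin{theorem}[Heights of modular functions]\label{T:height}
Let $N\geq3$ and $r=\lceil 3\log_2N\rceil$. Every nonconstant $f\in K_N$ satisfies $h(f)>10^{-6}r^{-17}$.
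\end{theorem}

Fix $N$ and $r$ as in the theorem, so that $r\geq5$. Put
\[
\delta=10^{-6}r^{-17},\qquad \eta=\frac1{60r^5},\qquad L=\lcm(1,\dots,r+1),\qquad M_*=NL^r,
\]
and let $\cF(M)=\{g\in K_M: h(g)\leq\delta\}$. The set $\cF(M)$ is stable under $G$, and $t_m^{\pm1}\cF(M)\subseteq\cF(mM)$.

The first lemma, proved in \S\ref{S:spaces}, assembles the functions of small height into $G$-spaces of small dimension. The second, proved in \S\ref{S:weights}, shows that such a space cannot be stable under all of $t_1,\dots,t_{r+1}$.

\begin{lemma}\label{L:spaces}
Assume that $p=0$ or $p>r+1$. There are a $G$-space $U$, a $G$-equivariant $K$-linear map $\Phi\colon U\to\Omega$, and vectors $[g]\in U$ for $g\in\cF(M_*)$, with $\sigma[g]=[\sigma g]$ and $\Phi[g]=dg$, for which the following holds. For $M\mid M_*$, let $V(M)$ be the span of the $[g]$ with $g\in\cF(M)$.
\begin{enumerate}
\item If $M\leq N(r+1)^r$, then $\dim V(M)\leq r$.
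\item Suppose $\dim V(M)\leq r$. If two bases of $V(M)$ consist of vectors $[g]$ with $g\in\cF(M_*)$, then the transition matrices between them have height at most $\eta$.
\item If $m\leq r+1$ and $mM\mid M_*$, there is an injective $t_m$-semilinear map $V(M)\to V(mM)$ that sends $[g]$ to $[t_mg]$ for all $g\in\cF(M)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:rigid}
Assume that $p=0$ or $p>r+1$. Let $V$ be a $G$-space of dimension $\rho\leq r$ with an $\eta$-stable basis $\be$. Let $\Phi\colon V\to\Omega$ be a nonzero $G$-equivariant $K$-linear map with $\Phi(e_i)=dg_i$, where $h(g_1,\dots,g_\rho)\leq\eta$. Then for some $m\leq r+1$ there is no $\eta$-bounded lift of $t_m$ to $(V,\be)$.
\end{lemma}

The remaining two lemmas are proved in \S\ref{S:smallp}.

\begin{lemma}\label{L:smallp}
If $p>0$, then every nonconstant $f\in K$ satisfies $h(f)\geq1/(30p)$.
\end{lemma}

\begin{lemma}\label{L:igusa}
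Let $p>0$, and let $f$ be a function on $X(p^e;N)$ with $\deg f<\frac1{24}\deg j$. Then $f\in K_N$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:height} from Lemmas~\ref{L:spaces}--\ref{L:smallp}]
If $0<p\leq r+1$, apply Lemma~\ref{L:smallp}. So assume that $p=0$ or $p>r+1$, and suppose that $\cF(N)$ contains a nonconstant $f$. Extracting $p$th roots lowers the height, so we may assume $df\neq0$. Then $\Phi$ is nonzero on $V(N)$.

We construct $M_0=N,M_1,\dots,M_r$ with
\[
N\mid M_a\mid NL^a,\qquad M_a\leq N(r+1)^a,\qquad \dim V(M_a)\geq a+1 .
\]
Suppose that $M=M_a$ has been found, with $a<r$. By Lemma~\ref{L:spaces}(1), the space $V=V(M)$ has dimension $\rho\leq r$. Choose a basis $e_i=[g_i]$ with $g_i\in\cF(M)$. It is $\eta$-stable by Lemma~\ref{L:spaces}(2), and $h(g_1,\dots,g_\rho)\leq r\delta\leq\eta$.

Let $m\leq r+1$, and suppose that $V(mM)=V$. Then the map $t$ of Lemma~\ref{L:spaces}(3) is a bijection of $V$. If $\sigma t_m=t_m\sigma'$, the maps $\sigma t$ and $t\sigma'$ are semilinear for the same automorphism and agree on the vectors $[g]$, so they are equal. By Lemma~\ref{L:spaces}(2), $t$ is an $\eta$-bounded lift of $t_m$.

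Lemma~\ref{L:rigid} therefore gives an $m\leq r+1$ with $V(mM)\supsetneq V$, and we put $M_{a+1}=mM$. In the end $\dim V(M_r)\geq r+1$, which contradicts Lemma~\ref{L:spaces}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} from Theorem~\ref{T:height} and Lemma~\ref{L:igusa}]
Let $f$ be a function of degree $\gon(X)$ on $X$. We may assume $\gon(X)<\mu/24$. The ratio $\deg f/\deg j$ is unchanged by pullback, so $f\in K$ and $h(f)=\gon(X)/\mu$.

The field $k(j,f)\subset K$ corresponds to a congruence subgroup of $\SL_2(\Z)$ that contains $-1$ and has index at most $\mu$. The level of such a subgroup is at most its index \cite{Sto}. Hence $f\in K_N$ for some $N\leq\mu$. We have $N\geq3$, because nonconstant elements of $K_1$ or $K_2$ have height at least $1/6$. Now apply Theorem~\ref{T:height}, noting that $\lceil3\log_2N\rceil\leq3\log_22\mu$.
\end{proof}

\section{Applications}\label{S:applications}

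All implied constants in this section are absolute.

\begin{example}[The standard families]\label{Ex:standard}
Let $N\geq2$ be invertible in $k$. The curves $X_0(N)$, $X_1(N)$ and $X(N)$ have indices $\gg N$, $\gg N^2$ and $\gg N^3$, and each index is at most $N^3$. Thus
\[
\gon X_0(N)\gg\frac{N}{(\log N)^{17}},\qquad
\gon X_1(N)\gg\frac{N^2}{(\log N)^{17}},\qquad
\gon X(N)\gg\frac{N^3}{(\log N)^{17}}.
\]
\end{example}

Let $C$ be a curve of gonality $\gamma$ over $k$, and let $A$ be an elliptic curve over $k(C)$ with $j(A)\notin k$. The torsion of $A$ gives a representation
\[
\Gal\bigl(k(C)^{\mathrm{sep}}/k(C)\bigr)\longrightarrow \Z_p^\times\times\prod_{\ell\neq p}\SL_2(\Z_\ell).
\]
The first factor comes from the \'etale quotient of $A[p^\infty]$, and is omitted if $p=0$. Poonen \cite{Poo} bounded the index of the image in terms of $p$ and $\gamma$. With Theorem~\ref{T:main} as input, his deduction gives the following.

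\begin{corollary}[Galois images]
The image of this representation has index $\ll\gamma(\log2\gamma)^{17}$. If $A(k(C))$ contains a point of order $n$, with $n$ invertible in $k$, then $n\ll\gamma^{1/2}(\log2\gamma)^{17/2}$.
\end{corollary}

\begin{proof}
Let $I$ be the image at a finite level $p^eN$, and let $X$ be the quotient of $X(p^e;N)$ by $\pm I$. If $X$ has index $\mu$, then $I$ has index at most $2\mu$. The curve $A$ defines a nonconstant map $C\to X$. Such a map, separable or not, forces $\gon(X)\leq\gon(C)$ \cite[Proposition~1.1]{Poo}. Theorem~\ref{T:main} gives $\mu/(\log2\mu)^{17}\ll\gamma$, and hence $\mu\ll\gamma(\log2\gamma)^{17}$. This holds at every level, which proves the first claim. For the second, apply the same argument to $C\to X_1(n)$.
\end{proof}

\section{Lemmas}\label{S:lemmas}

Let $V$ be a $G$-space, and let $V_M$ be the set of vectors fixed by $\Gal(K/K_M)$. For sufficiently divisible $M$ we have $V=K\otimes_{K_M}V_M$. A \emph{lattice} in $V$ is a vector bundle $E$ on such an $X(M)$ whose generic fiber is $V_M$. We identify a lattice with its pullbacks to higher levels. The group $G$ acts on lattices by $(\sigma E)_{\sigma x}=\sigma(E_x)$. A basis $\be$ spans a lattice $\Lambda(\be)$, which is a trivial bundle.

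For lattices $E,E'$ on $X(M)$ and a point $x$, let $d_x(E,E')$ be the least $n\geq0$ such that $\fm_x^nE_x\subseteq E'_x$ and $\fm_x^nE'_x\subseteq E_x$. Set
\[
d(E,E')=\frac1{\mu_M}\sum_{x\in X(M)}d_x(E,E').
\]
Pullback multiplies $d_x$ by the ramification index, so $d$ does not depend on $M$. It is a $G$-invariant metric. If $\be'=A\be$, then
\begin{equation}\label{E:bases}
d(\Lambda(\be),\Lambda(\be'))\leq h(A)+h(A^{-1}).
\end{equation}

We first show that an almost invariant lattice is close to an invariant one. Statements of this type for subgroups and subspaces appear in \cite{BL}. The sum of all translates of the lattice would be too large for us, so we work one orbit at a time.

\begin{lemma}\label{L:invariant}
If $\be$ is an $\eta$-stable basis, there is a $G$-invariant lattice $E$ with $d(E,\Lambda(\be))\leq6\eta$.
\end{lemma}

\begin{proof}
Choose $M$ with $\be\subset V_M$, and put $\Gamma=\Gal(K_M/K_1)$ and $\Lambda=\Lambda(\be)$. If $\sigma\be=A_\sigma\be$, then $A_\sigma^{-1}=\sigma(A_{\sigma^{-1}})$. So $d(\sigma\Lambda,\Lambda)\leq2\eta$ by \eqref{E:bases}. The function
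\[
a(x)=\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}d_x(\sigma\Lambda,\Lambda)
\]
therefore has finite support and satisfies $\sum_xa(x)\leq2\eta\mu_M$.

In each orbit $O$ of $\Gamma$, choose a point $x$ at which $a$ is smallest. For $\tau$ in the stabilizer $\Gamma_x$ and any $\sigma\in\Gamma$,
\[
d_x(\tau\Lambda,\Lambda)\leq d_x(\tau\Lambda,\tau\sigma\Lambda)+d_x(\tau\sigma\Lambda,\Lambda)
=d_x(\Lambda,\sigma\Lambda)+d_x(\tau\sigma\Lambda,\Lambda).
\]
Averaging over $\sigma$ gives $d_x(\tau\Lambda,\Lambda)\leq2a(x)$. Define $E_x=\sum_{\tau\in\Gamma_x}\tau(\Lambda_x)$. This module is $\Gamma_x$-stable, and $d_x(E,\Lambda)\leq2a(x)$. Extend the definition to $O$ by $E_{\sigma x}=\sigma(E_x)$. Then
\[
\sum_{y\in O}d_y(E,\Lambda)=\frac{|O|}{|\Gamma|}\sum_{\sigma\in\Gamma}d_x(E,\sigma^{-1}\Lambda)\leq3|O|\,a(x)\leq3\sum_{y\in O}a(y).
\]
In particular $E_y=\Lambda_y$ for all but finitely many $y$, so the modules $E_y$ define a lattice. It is invariant by construction, and summing over the orbits gives the bound.
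\end{proof}

A lattice $E$ on $X(M)$ defines a valuation $\nu_E$ on $V$. Namely, for a basis $u_1,\dots,u_\rho$ of the stalk $E_\infty$ and $c_i\in K$, put $\nu_E(\sum c_iu_i)=\min v(c_i)$. This is independent of the basis and of $M$. For two lattices on $X(M)$ and all nonzero $y\in V$,
\begin{equation}\label{E:norms}
|\nu_E(y)-\nu_{E'}(y)|\leq d_\infty(E,E')/M .
\end{equation}

\begin{lemma}\label{L:basis}
Let $E$ be a $G$-invariant lattice. There are a basis $b_1,\dots,b_\rho$ of $V$ consisting of $G$-invariant vectors, and numbers $w_i\in(-\frac12,\frac12]$, such that
\[
\nu_E\Bigl(\sum c_ib_i\Bigr)=\min_i\,\bigl(v(c_i)+w_i\bigr)\qquad\text{for all }c_i\in K .
\]
\end{lemma}

\begin{proof}
Let $E$ be defined on $X(M)$, put $\Gamma=\Gal(K_M/K_1)$, and let $\pi$ be a uniformizer at $\infty$. The stabilizer $\Gamma_\infty$ is cyclic of order $M$, and it acts on $\fm_\infty/\fm_\infty^2$ by a faithful character. Choose a basis $u_i$ of $E_\infty$ that reduces to a basis of eigenvectors in the fiber. There are integers $n_i\in(-M/2,M/2]$ such that $\pi^{n_i}u_i$ is fixed by $\Gamma_\infty$ modulo $\fm_\infty^{n_i+1}E_\infty$.

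By weak approximation, choose $y_i\in V_M$ that is congruent to $\pi^{n_i}u_i$ modulo $\fm_\infty^{n_i+1}E_\infty$ and lies in $\fm_x^{n_i+1}E_x$ for every other cusp $x$. Then $b_i=\frac1M\sum_{\sigma\in\Gamma}\sigma y_i$ is invariant and satisfies the same congruence at $\infty$. Hence the vectors $\pi^{-n_i}b_i$ form a basis of $E_\infty$, and we take $w_i=n_i/M$.
\end{proof}

We call $W(E)=\{w_1,\dots,w_\rho\}\subset\R/\Z$ the set of \emph{weights} of $E$. The next lemma will be applied to this set. Distances between finite subsets of $\R/\Z$ are Hausdorff distances.

\begin{lemma}\label{L:circle}
Let $W\subset\R/\Z$ be a nonempty set with at most $r$ elements, and let $\varepsilon\geq0$ satisfy $(2r+3)r^2\varepsilon<1$. If $mW$ is within $\varepsilon$ of $W$ for $m=1,\dots,r+1$, then $\|w\|\leq2\varepsilon$ for all $w\in W$.
\end{lemma}

\begin{proof}
Let $w\in W$. Two of the points $w,2w,\dots,(r+1)w$ are within $\varepsilon$ of the same element of $W$. So $\|bw\|\leq2\varepsilon$ for some $1\leq b\leq r$, and $w$ is within $2\varepsilon$ of a point $w^*$ of order at most $r$. Let $W^*$ be the set of these points.

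For $m\leq r$, the distance from $W^*$ to $mW^*$ is at most $2\varepsilon+\varepsilon+2m\varepsilon<1/r^2$. Distinct points of order at most $r$ are at least $1/r^2$ apart, so $mW^*=W^*$. It follows that $W^*=r!\,W^*=\{0\}$.
\end{proof}

\section{Weights at the cusp}\label{S:weights}

In this section we prove Lemma~\ref{L:rigid}, and we keep its hypotheses. In particular $p\neq2,3$. Put $\Lambda=\Lambda(\be)$, let $E$ be the lattice given by Lemma~\ref{L:invariant}, and let $b_i$ and $w_i$ be as in Lemma~\ref{L:basis}. Choose $M\geq3$ such that $E$ and $\Lambda$ are defined on $X(M)$, with $e_i\in V_M$ and $g_i\in K_M$ for all $i$.

\subsection{A weight away from zero}

\begin{lemma}\label{L:nonzero}
Some $w\in W(E)$ has $\|w\|>1/12$.
\end{lemma}

\begin{proof}
Suppose that $|w_i|\leq1/12$ for all $i$. Let $E'$ be the lattice that agrees with $E$ away from the cusps and is spanned by the $b_i$ at each cusp. It is $G$-invariant. There are $\mu_M/M$ cusps, and at each of them $d_x(E,E')=M\max|w_i|\leq M/12$. Hence
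\[
d(E',\Lambda)\leq\tfrac1{12}+6\eta<\tfrac16 .
\]
So there is an effective divisor $D$ of degree less than $\mu_M/6$ with $\Lambda(-D)\subseteq E'\subseteq\Lambda(D)$.

The stabilizer of each cusp has order invertible in $k$, and it acts trivially on the fiber of $E'$. By (F1), the bundle $E'$ therefore descends to the $j$-line with orbifold points of orders $3$ and $2$ at $j=0$ and $j=1728$. This orbifold is the weighted projective line $\PP(2,3)$. Every vector bundle on it is a direct sum of line bundles $\cO(n)$, where $\cO(n)$ has degree $n/6$ (see \cite{MT}). Indeed, the graded module of sections is reflexive over a polynomial ring in two variables, and so it is free.

Let $\mathcal L$ be the pullback to $X(M)$ of one summand $\cO(n)$. Since $\mathcal L$ is a direct summand of $E'$ and $\Lambda$ is trivial, there are nonzero maps $\cO(-D)\to\mathcal L\to\cO(D)$. Thus $|n|\mu_M/6=|\deg\mathcal L|\leq\deg D<\mu_M/6$, and $n=0$. We conclude that $E'$ has a basis of $G$-invariant global sections.

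Let $u$ be one of these sections and put $\omega=\Phi(u)$. This differential is $G$-invariant, so it comes from the $j$-line. We have $u=\sum c_ie_i$, where the poles of the $c_i$ are bounded by $D$, and so $\omega=\sum c_i\,dg_i$. The polar divisor of $\omega$ on $X(M)$ thus has degree at most $\deg D+2\eta\mu_M<\mu_M/3$.

If $\omega$ has order $n$ at a point of the $j$-line with ramification index $\iota$, then it has order $\iota(n+1)-1$ at each of the $\mu_M/\iota$ points above. A pole at a finite value of $j$ would therefore contribute at least $\mu_M/3$ to the polar degree on $X(M)$. A multiple pole at $j=\infty$ would contribute more than $\mu_M$. So $\omega$ is a differential on $\PP^1$ with at most one pole, and that pole is simple. Hence $\omega=0$. The sections $u$ span $V$, which contradicts $\Phi\neq0$.
\end{proof}

\subsection{The effect of a Hecke correspondence}

\begin{lemma}\label{L:hecke}
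If $t_m$ has an $\eta$-bounded lift $t$, then $mW(E)$ is within $14m^2\eta$ of $W(E)$.
\end{lemma}

\begin{proof}
Let $G_m\subseteq G$ be the stabilizer of $t_mj$. For $\sigma\in G_m$, the automorphism $\sigma'=t_m^{-1}\sigma t_m$ fixes $j$. So $\sigma'\in G$ and $\sigma t=t\sigma'$. If moreover $\sigma$ fixes $K_{mM}$, then $\sigma'$ fixes $K_M$, and hence $t(V_M)\subseteq V_{mM}$.

The inclusion $t_m\colon K_M\to K_{mM}$ defines a morphism $X(mM)\to X(M)$ that sends $\infty$ to $\infty$. Given a lattice on $X(M)$, we pull it back along this morphism and use $t$ to identify its generic fiber with $V_{mM}$. We denote this operation on lattices by $t$. It preserves distances by \eqref{E:degree}, and $t\Lambda=\Lambda(t\be)$. Using \eqref{E:bases}, we get
\[
d(E,tE)\leq d(E,\Lambda)+d(\Lambda,t\Lambda)+d(t\Lambda,tE)\leq6\eta+2\eta+6\eta=14\eta .
\]

Both $E$ and $tE$ are $G_m$-invariant, so $d_x(E,tE)$ is constant on the $G_m$-orbit of $\infty$ in $X(mM)$. The fixed field of $G_m$ is $k(j,t_mj)\subset k((q))$, on which $v$ has value group $\Z$. The orbit therefore has $\mu_{mM}/(\psi(m)\,mM)$ points. This gives $d_\infty(E,tE)/(mM)\leq14\psi(m)\eta$, and by \eqref{E:norms},
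\begin{equation}\label{E:close}
|\nu_E(y)-\nu_{tE}(y)|\leq14m^2\eta\qquad\text{for all nonzero }y\in V .
\end{equation}

Since $v(t_mc)=m\,v(c)$ for $c\in K$, we have $\nu_{tE}(ty)=m\,\nu_E(y)$. Consequently
\[
\nu_{tE}\Bigl(\sum c_i\,tb_i\Bigr)=\min_i\,\bigl(v(c_i)+mw_i\bigr).
\]
The bases $(b_i)$ and $(tb_i)$ of $V$ are both fixed by $G_m$, so both are bases of $V^{G_m}$ over $k(j,t_mj)$. On the nonzero vectors of $V^{G_m}$, the set of values of $\nu_E$ is thus $\bigcup(w_i+\Z)$, and the set of values of $\nu_{tE}$ is $\bigcup(mw_i+\Z)$. The lemma follows from \eqref{E:close}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:rigid}]
Suppose that $t_m$ has an $\eta$-bounded lift for every $m\leq r+1$. Put $\varepsilon=14(r+1)^2\eta$. Since $r\geq5$,
\[
(2r+3)r^2\varepsilon\leq\frac{13}5\cdot\frac{36}{25}\cdot\frac{14}{60}<1 .
\]
By Lemmas~\ref{L:hecke} and~\ref{L:circle}, every $w\in W(E)$ has $\|w\|\leq2\varepsilon<1/12$. This contradicts Lemma~\ref{L:nonzero}.
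\end{proof}

\section{Spaces of formal differentials}\label{S:spaces}

In this section we prove Lemma~\ref{L:spaces}. We assume that $p=0$ or $p>r+1$, so $L$ is invertible in $k$.

Let $S(M)$ be the $K$-vector space with a basis of symbols $[g]$, one for each $g\in\cF(M)$. The group generated by $G$ and the $t_m$ acts on $\bigcup_MS(M)$ by $\sigma(a[g])=\sigma(a)[\sigma g]$. The $K$-linear map $\Phi$ defined by $\Phi[g]=dg$ is equivariant for this action.

We will divide only by those elements of $\ker\Phi$ that have small height. Put
\[
n=70r^3,\qquad H=3r^5\delta .
\]
A \emph{short relation} is an element $\sum_{i=1}^sa_i[g_i]$ of $\ker\Phi$ in which the $g_i$ are distinct, $s\leq n$, and $h(a_1,\dots,a_s)\leq H$. Let $R(M)$ be the span of the short relations that lie in $S(M)$. It is $G$-stable, and
\begin{equation}\label{E:relations}
t_m^{\pm1}R(M)\subseteq R(mM).
\end{equation}

\begin{lemma}\label{L:short}
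In each of the following cases, any $s$ distinct elements of $\cF(M)$ support a nonzero short relation:
\begin{enumerate}
\item[(a)] $M\leq N(r+1)^r$ and $s=r+1$;
\item[(b)] $\log_2M\leq3r^2$ and $s=9r^2+1$;
\item[(c)] $\log_2M\leq23r^3$ and $s=n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $T=(r+1)^4-1$ in case (a), and $T=1$ in the other cases. Since $r\geq5$ and $N^3\leq2^r$, in each case we have
\[
s\leq n,\qquad sT\delta\leq H\leq1,\qquad (T+1)^s>M^3+1 .
\]
Let $g=(g_1,\dots,g_s)$ be the given functions. Consider the $(T+1)^s$ monomials in $g$ of degree at most $T$ in each variable. Their poles on $X(M)$ are bounded by one effective divisor of degree at most $sT\delta\mu_M\leq M^3$. So they span a $k$-vector space of dimension at most $M^3+1$, and they are linearly dependent.

Among the nonzero polynomials over $k$ that have degree at most $T$ in each variable and vanish at $g$, choose $P$ of least total degree. Then $P$ is not constant, and if $p>0$ it is not a $p$th power. Hence some partial derivative $\partial_iP$ is a nonzero polynomial, and $(\partial_iP)(g)\neq0$ by minimality. The element $\sum_i(\partial_iP)(g)\,[g_i]$ is therefore nonzero. It lies in $\ker\Phi$, and its coefficient tuple has height at most $sT\delta\leq H$ by (H1).
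\end{proof}

Relations of higher level may imply new relations in $S(M_*)$. We now choose a level at which one more step produces nothing new. Consider the increasing chain
\[
R_i=R(M_*L^i)\cap S(M_*),\qquad i\geq0 .
\]
The elementary bound $L\leq4^{r+1}$ gives $\log_2M_*\leq r/3+2r(r+1)\leq3r^2$. By Lemma~\ref{L:short}(b), $R_0$ has codimension at most $9r^2$ in $S(M_*)$. We may therefore fix $i_0\leq9r^2$ with $R_{i_0}=R_{i_0+1}$. Put
\[
M'=M_*L^{i_0},\qquad U=S(M')/R(M').
\]
We have $\log_2M'\leq3r^2+18r^2(r+1)\leq23r^3$. By Lemma~\ref{L:short}(c), $U$ is finite-dimensional, and so it is a $G$-space. The map $\Phi$ descends to $U$. We keep the notation $[g]$ for the image of a symbol in $U$.

\begin{lemma}\label{L:coordinates}
Let $g,g_1,\dots,g_\rho\in\cF(M')$. Suppose that the $[g_i]$ are linearly independent in $U$ and that $[g]=\sum a_i[g_i]$. Then $h(a_1,\dots,a_\rho)\leq n(n+1)H$.
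\end{lemma}

\begin{proof}
Let $B\subseteq\cF(M')$ be a maximal subset that supports no nonzero short relation. By Lemma~\ref{L:short}(c), such a set exists and $|B|<n$. For $f\in B$, let $c_f\in K^B$ be the corresponding standard basis vector. For any other $f\in\cF(M')$, there is a short relation supported on $B\cup\{f\}$ in which $[f]$ has a nonzero coefficient. Dividing by this coefficient and using (H2), we obtain $c_f\in K^B$ with
\[
[f]\equiv\sum_{b\in B}c_{f,b}\,[b]\pmod{R(M')},\qquad h(c_f)\leq H .
\]
The $K$-linear map $c\colon S(M')\to K^B$ given by $[f]\mapsto c_f$ is surjective, and its kernel lies in $R(M')$. Thus $U=K^B/c(R(M'))$.

By (H1), the image under $c$ of a short relation has height at most $(n+1)H$. Choose a basis $z_1,\dots,z_s$ of $c(R(M'))$ consisting of such images. The vectors $z_1,\dots,z_s,c_{g_1},\dots,c_{g_\rho}$ are linearly independent, so $s+\rho<n$. Their span contains $c_g$, and the coefficient of $c_{g_i}$ in $c_g$ is $a_i$.

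Cramer's rule gives $a_i=\Delta_i/\Delta_0$, where $\Delta_0\neq0$ and each $\Delta_i$ is, up to sign, a minor of the matrix formed by these vectors and $c_g$. There are at most $n$ vectors, each of height at most $(n+1)H$, and a minor has degree at most one in each vector. So $h(\Delta_0,\dots,\Delta_\rho)\leq n(n+1)H$ by (H1), and (H2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:spaces}]
We use the space $U$ just constructed. Part (1) follows from Lemma~\ref{L:short}(a).

For (2), a transition matrix has at most $r$ rows, and Lemma~\ref{L:coordinates} applies to each row. Its height is therefore at most
\[
r\,n(n+1)H\leq r\cdot70r^3\cdot71r^3\cdot3r^5\delta=\frac{14910}{10^6\,r^5}<\eta .
\]

For (3), note that the kernel of $S(M_*)\to U$ is $R_{i_0}$, and that $m\mid L$. Let $y\in S(M)$, so that $t_my\in S(mM)\subseteq S(M_*)$. If $y\in R_{i_0}$, then \eqref{E:relations} gives $t_my\in R_{i_0+1}=R_{i_0}$. Conversely, if $t_my\in R_{i_0}$, then \eqref{E:relations} gives $y=t_m^{-1}(t_my)\in R_{i_0+1}=R_{i_0}$. So $t_m$ induces a well-defined injective map $V(M)\to V(mM)$.
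\end{proof}

\section{Small characteristics and Igusa curves}\label{S:smallp}

Assume that $p>0$. Both remaining lemmas follow from one observation. Let $\phi\colon Y\to Y$ be a nonconstant $k$-morphism of a smooth projective curve, and let $f\colon Y\to\PP^1$ satisfy $f\circ\phi\neq f$. The fixed scheme of $\phi$ is contained in the pullback of the diagonal under $(f,f\circ\phi)\colon Y\to\PP^1\times\PP^1$. Therefore
\begin{equation}\label{E:fixed}
\deg\operatorname{Fix}(\phi)\leq(1+\deg\phi)\deg f .
\end{equation}

\subsection{Supersingular points}
The use of supersingular points to bound gonality goes back to Ogg \cite{Ogg}, and the count below is the one used in \cite{Poo}. The inequality \eqref{E:fixed} allows $f$ to be defined over $k$ rather than over $\F_{p^2}$.

\begin{proof}[Proof of Lemma~\ref{L:smallp}]
Let $f\in K_N$ with $N\geq3$. Let the Frobenius of $\F_{p^2}$ act on $(\Z/N)^2$ as multiplication by $-p$. Symplectic level structures with values in this Galois module define a model of $X(N)$ over $\F_{p^2}$. Every supersingular elliptic curve has a model over $\F_{p^2}$ whose Frobenius endomorphism is $-p$. So all supersingular points are rational on this model of $X(N)$. By the mass formula $\sum_A1/|\Aut A|=(p-1)/24$, their number is
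\[
|\SL_2(\Z/N)|\cdot\frac{p-1}{24}=\frac{(p-1)\mu_N}{12}.
\]
Let $\phi$ be the $k$-linear Frobenius endomorphism of the model. It has degree $p^2$, so $f\circ\phi\neq f$, and it fixes all these points. By \eqref{E:fixed},
\[
h(f)\geq\frac{p-1}{12(p^2+1)}\geq\frac1{30p}.\qedhere
\]
\end{proof}

\subsection{Removing the Igusa level}
Write $Y_e=X(p^e;N)$, and let $\varphi$ denote Euler's function. The cover $Y_e\to Y_0=X(N)$ is totally ramified at the supersingular points and \'etale elsewhere. For $e\geq1$, Igusa's genus formula states that
\begin{equation}\label{E:igusa}
2g(Y_e)-2+\#\{\text{cusps of }Y_e\}=p^e\varphi(p^e)\,\mu_N/12;
\end{equation}
see \cite{Ig68} and \cite[Chapter~12]{KM}. The following argument is a geometric analogue of the treatment of ramified primes in \cite{AD}.

\begin{proof}[Proof of Lemma~\ref{L:igusa}]
By induction, it suffices to show that $f$ descends from $Y_e$ to $Y_{e-1}$ when $e\geq1$. The cover $Y_e\to Y_{e-1}$ is cyclic, of degree $p-1$ if $e=1$ and of degree $p$ otherwise. We may assume that it is nontrivial. Let $\sigma$ generate its Galois group. On $Y_e$ we have $\deg j=\varphi(p^e)\mu_N$, and we claim that $\deg\operatorname{Fix}(\sigma)\geq\frac1{12}\deg j$.

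If $e=1$, this holds because $\sigma$ fixes the $(p-1)\mu_N/12$ supersingular points. If $e\geq2$, the different of the cover has degree $(p-1)\deg\operatorname{Fix}(\sigma)$. By the Riemann--Hurwitz formula and \eqref{E:igusa}, this degree equals $p^e\bigl(\varphi(p^e)-\varphi(p^{e-1})\bigr)\mu_N/12$. Hence $\deg\operatorname{Fix}(\sigma)=p^{e-1}\varphi(p^e)\mu_N/12$, which proves the claim.

If $f\circ\sigma\neq f$, then \eqref{E:fixed} gives $\deg f\geq\frac1{24}\deg j$, contrary to the hypothesis. So $f$ is fixed by $\sigma$, and it descends to $Y_{e-1}$.
\end{proof}

\end{document}
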